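\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Ghys problem and PL groups]{Ghys problem and groups\\ of piecewise linear transformations}
\author{Claude}
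\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57S05, 57Q99; secondary 14P10, 20E32, 37E05.}
\keywords{PL homeomorphism, rectangle exchange, semialgebraic action, free dimension.}

\begin{abstract}
We prove that if $M$ and $N$ are closed connected PL manifolds, $\dim M\ge 2$, and there is a homomorphism of abstract groups
\[\PL_0(M)\to \PL(N)\]
with nonabelian image, then $\dim M\le\dim N$. If the dimensions are equal then $N$ is a finite PL covering of $M$ and the action is lifted from $M$. This solves the piecewise linear version of a problem of Ghys.

The inequality holds for all actions by semialgebraic bijections, and also for groups of rectangle exchanges. We answer the questions of Cornulier and Lacourte \cite{CL} on embeddings and isomorphisms of the latter groups.
\end{abstract}

\maketitle

\section{Introduction}\label{i}

By classical theorems of Whittaker \cite{Wh} and Filipkiewicz \cite{Fi}, a closed manifold can be recovered from its group of homeomorphisms or diffeomorphisms. Embeddings of such groups are less rigid, since a group acting on $M$ also acts on $M\times S^1$. Ghys \cite{Gh} asked whether a nontrivial homomorphism ${\rm Diff}_0(M)\to{\rm Diff}_0(N)$ can ever lower the dimension. Mann \cite{Ma15} showed that it cannot when $\dim N=1$. Hurtado \cite{Hu} settled the smooth case in general and proved that in equal dimensions all homomorphisms come from coverings. Chen and Mann \cite{CM} treated groups of homeomorphisms and described the orbits in terms of configuration spaces.

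The third classical category of manifolds is missing from this list. Write $\PL(N)$ for the group of piecewise linear homeomorphisms of $N$, and $\PL_0(M)$ for the subgroup of $\PL(M)$ generated by the elements that are compactly supported in charts.

\begin{problem}\label{i:1}
If $\PL_0(M)$ embeds into $\PL(N)$, is $\dim M\le\dim N$? What are the embeddings when $\dim M=\dim N$?
\end{problem}

The proofs in \cite{Hu,CM} rest on automatic continuity, while $\PL(M)$ carries no Polish group topology at all \cite{Ma17}. Finite subgroups do not help either, as the group of a cube relative to its boundary is torsion-free \cite{CR}. Bleak \cite{Bl} proposed certain wreath products as a test of dimension for PL groups and showed that the test works for one-dimensional targets. To our knowledge, Problem \ref{i:1} has remained open.

A similar problem concerns discontinuous maps. A {\em rectangle} in $\R^n$ is a product of intervals $[a_i,b_i)$ and a {\em multirectangle} is a finite union of rectangles. A {\em rectangle exchange} is a bijection between multirectangles which is a translation on each member of a finite partition into rectangles. The rectangle exchanges of $M$ onto itself form a group $\Rec(M)$; for $n=1$ this is the group of interval exchanges. Cornulier and Lacourte \cite[Section 1]{CL} raised the following.

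\begin{problem}\label{i:2}
Let $M_i\sub\R^{n_i}$, $i=1,2$, be nonempty multirectangles.
\begin{enumerate}[(a)]
\item If $\Rec(M_1)$, or its derived subgroup, embeds into $\Rec(M_2)$, is $n_1\le n_2$?
\item Is every isomorphism $\Rec(M_1)\to\Rec(M_2)$ induced by a rectangle exchange composed with a monomial linear map?
\end{enumerate}
\end{problem}

A positive answer to (b) classifies these groups up to isomorphism, which is singled out in \cite{CL} as the main open question. The one-dimensional case of (b) is a theorem of Novak \cite{No}.

In this paper we solve both problems. The main idea comes from the proof of the Marde\v{s}i\'c conjecture by Mart\'{\i}nez-Cervantes and Plebanek \cite{MP}. Their free dimension records the degree of growth of joint refinements of finite covers. They bound it from below by passing from uncountable families to subfamilies of bounded complexity and then counting the points of a grid.

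To see how this applies here, suppose that the PL group of a $3$-cube acts on a surface $X$. We attach to each $x\in X$ a finite subset of the cube, called its support. For every coordinate direction there are uncountably many group elements whose fixed sets in $X$ tell on which side of a plane the support lies. Nothing is known about the complexity of these fixed sets, but infinitely many of them share a common bound. Taking $k$ of them for each direction, we cut $X$ into at least $k^3$ parts. However, $3k$ sets of bounded complexity cut a surface into only $O(k^2)$ parts. The argument works for all actions by semialgebraic bijections; see Theorem \ref{d:1}.

The chief difficulty is to show that supports are finite; a priori the action might even be free. We overcome it in Section \ref{m} by further counting of the same kind. Supports are defined in Section \ref{s} and the dimension inequality is proved in Section \ref{d}. Section \ref{r} deals with equal dimensions. There we use the fact that only finitely many points share a given nonempty support. Such a set of points plays the role of the last, merely infinite, factor in \cite[Theorem 3.1]{MP}.

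The earlier work closest to Problem \ref{i:2}(a) is that of Matte Bon \cite{MB} on full groups over the Cantor set. He obtains equivariant maps into spaces of finite sets, and obstructions to embeddings in terms of complexity, when the leaves of the target have finite asymptotic dimension. Applied to suitable countable subgroups, his results may well give another proof of \ref{i:2}(a). They do not cover groups of PL homeomorphisms, and we need no assumption on the geometry of orbits.

\section{Multiplicity of commuting groups}\label{m}

Throughout this section $X$ is a semialgebraic set of dimension $d\ge1$. We write $\SA(X)$ for the group of all bijections of $X$ with semialgebraic graph; they need not be continuous.

A {\em semialgebraic family} of sets is the collection of fibres of one semialgebraic set over a semialgebraic set of parameters. Families of bijections are defined by means of their graphs. A finite union of such families is again one. By the Tarski--Seidenberg theorem, so is every family obtained from them by a first-order definition. As there are only countably many formulas, {\em $\SA(X)$ is a countable union of semialgebraic families}.

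The {\em atoms} of a finite collection of subsets of $X$ are those of the Boolean algebra it generates. The following bound is well known.

\begin{lemma}\label{m:1}
For every semialgebraic family $\cE$ of subsets of $X$ there is a constant $C$ such that any $k\ge1$ members of $\cE$ have at most $Ck^d$ atoms.
\end{lemma}

\begin{proof}
The set $X$ is a finite union of cells, each of which injects semialgebraically into $\R^d$. Hence we may take $X=\R^d$. Every member of $\cE$ is then determined by the signs of a bounded number of polynomials of bounded degree. Finally, $k$ polynomials of bounded degree in $d$ variables realize $O(k^d)$ sign conditions \cite{PR}.
\end{proof}

For a subset $F$ of a group put $\Delta F=\{b^{-1}a: a,b\in F,\ a\ne b\}$, and let $F^j$ be the set of products of $j$ elements of $F$. Two sets {\em commute} if they do so elementwise. The next lemma is a finite version of an argument familiar from the theory of dp-rank, cf.\ \cite[Chapter 4]{Si}.

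\begin{lemma}\label{m:2}
Let $\cH=\cH^{-1}\sub\SA(X)$ be a semialgebraic family containing the identity and let $m\ge 1$. There is $k=k(\cH,m)$ with the following property.

Suppose that $F_0,\ldots,F_d\sub\cH$ have at least $k$ elements each, $P_0,\ldots,P_d\sub\cH^{2d}$ have at most $m$ elements each, and $F_j$ commutes with $F_i\cup P_i$ whenever $j\neq i$. Then for every $x\in X$ there are $i\le d$, $e\in\Delta F_i$ and $c\in\cH^{2d}$ such that $c$ commutes with $P_i$ and $ex=cx$.
\end{lemma}

\begin{proof}
For $a\in F_i$ let
\[E(i,a)=\{ac'x: c'\in\cH^d,\ c'\mbox{ commutes with }P_i\}.\]
These sets belong to a semialgebraic family that depends only on $\cH$ and $m$. Let $C$ be its constant from Lemma \ref{m:1} and take $k>C(d+1)^d$. We may assume that $|F_i|=k$ for all $i$. The sets $E(i,a)$ then have fewer than $k^{d+1}$ atoms. Hence there are distinct tuples $(a_j),(b_j)\in F_0\times\ldots\times F_d$ such that $a_0\cdots a_dx$ and $b_0\cdots b_dx$ lie in one atom.

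Choose $i$ with $a_i\ne b_i$. The second point belongs to $E(i,b_i)$, so the first one does too. Writing $u=\prod_{j\ne i}a_j$, we get $a_iux=b_ic'x$ for some $c'\in\cH^d$ commuting with $P_i$. Since $u$ commutes with $F_i\cup P_i$, the elements $e=b_i^{-1}a_i$ and $c=u^{-1}c'$ are as required.
\end{proof}

\begin{lemma}\label{m:3}
Let $A_{ij}$, $0\le i,j\le d$, be pairwise commuting subgroups of $\SA(X)$ and let $F_{ij},F'_{ij}\sub A_{ij}$ be uncountable. For every $x\in X$ there are $i,j$ and $e\in\Delta F_{ij}$, $e'\in\Delta F'_{ij}$ such that $ee'x=e'ex$.
\end{lemma}

\begin{proof}
After passing to infinite subsets, all the sets $F_{ij},F'_{ij}$ lie in one family $\cH$ as in Lemma \ref{m:2}. Choose $B_{ij}\sub F'_{ij}$ of size $k(\cH,2)$.

Fix $i$ and apply Lemma \ref{m:2} to the infinite sets $F_{i0},\ldots,F_{id}$ and the finite sets
\[P_j=B_{ij}\cup\bigcup\{B_{i'j'}: i'\ne i,\ 0\le j'\le d\}.\]
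We obtain $j(i)$, $e_i\in\Delta F_{i,j(i)}$ and $c_i\in\cH^{2d}$ with $e_ix=c_ix$. Do this for every $i$ and put $B_i=B_{i,j(i)}$. Each $c_i$ commutes with all the sets $B_0,\ldots,B_d$.

We can therefore apply Lemma \ref{m:2} once more, to $B_0,\ldots,B_d$ and the sets $\{e_i,c_i\}$. This gives $i$, $e'\in\Delta B_i$ and $c'$ commuting with $e_i$ and $c_i$, such that $e'x=c'x$. Writing $e=e_i$ and $c=c_i$, we have
\[ee'x=ec'x=c'ex=c'cx=cc'x=ce'x=e'cx=e'ex.\qedhere\]
\end{proof}

Below, countable sets may be finite.

\begin{lemma}\label{m:4}
Let $A_0,\ldots,A_d$ be pairwise commuting subgroups of $\SA(X)$ without proper subgroups of countable index. For every $x\in X$ there is $i$ such that the stabilizer of $x$ in $A_i$ is normal in $A_i$.
\end{lemma}

\begin{proof}
Suppose otherwise. Then for every $i$ there is $g\in A_i$ such that $\Fix(g)\cap A_ix$ is a nonempty proper subset of the orbit $A_ix$. This subset is not invariant, so it has uncountably many translates $\Fix(aga^{-1})\cap A_ix$, $a\in A_i$. Hence some semialgebraic family contains infinitely many elements of $A_i$ whose fixed sets have distinct traces on $A_ix$.

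Given $k$, choose $k$ of these elements one by one, so that no trace is in the finite algebra generated by the earlier ones. Their fixed sets divide $A_ix$ into more than $k$ parts. For $a_j\in A_j$, an element of $A_i$ fixes $a_0\cdots a_dx$ if and only if it fixes $a_ix$. Thus the $(d+1)k$ chosen sets have more than $k^{d+1}$ atoms. For large $k$ this contradicts Lemma \ref{m:1}.
\end{proof}

\begin{definition}\label{m:5}
A group $A$ is {\em admissible} if
\begin{enumerate}
\item[(A1)] $A$ is simple;
\item[(A2)] $A$ has no proper subgroup of countable index;
\item[(A3)] there are uncountable $F,F'\sub A$ such that no element of $\Delta F$ commutes with an element of $\Delta F'$.
\end{enumerate}
\end{definition}

We say that a group {\em moves} $x$ if one of its elements does.

\begin{theorem}\label{m:6}
In any family of pairwise commuting admissible subgroups of $\SA(X)$, at most $d^2+3d$ members move a given point $x\in X$.
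\end{theorem}

\begin{proof}
Consider the members that move $x$. By Lemma \ref{m:4}, the stabilizer of $x$ is normal in all but at most $d$ of them. When it is normal, it is trivial by (A1). By Lemma \ref{m:3} and (A3), this happens for fewer than $(d+1)^2$ members.
\end{proof}

\section{Supports of points}\label{s}

A {\em box} is a product of $n$ bounded open intervals, and a {\em compact box} is the closure of a box. Fix a box $\Omega\sub\R^n$. We treat two groups $G$ at once:
\begin{enumerate}
\item[(PL)] $n\ge2$ and $G$ consists of the compactly supported PL homeomorphisms of $\Omega$;
\item[(Rec)] $n\ge1$ and $G$ is the union of the groups $\Rec(R)$ over all rectangles $R$ with $\overline R\sub\Omega$, their elements being extended by the identity.
\end{enumerate}
The support of $g\in G$ is the closure of the set of points it moves. For a box $Q\sub\Omega$ we write $G_Q$ for the group of elements supported in $Q$, and put $D_Q=[G_Q,G_Q]$.

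We begin with some elementary properties of these groups. The commutator manipulations below are standard and go back to Higman \cite{Hi} and Epstein \cite{Ep}. In the case (Rec) we use the theorem of Cornulier and Lacourte \cite{CL} that the derived subgroup of $\Rec(R)$ is simple and is the group generated by all {\em transpositions}, that is, maps swapping two disjoint rectangles by translations.

\begin{lemma}\label{s:1}
Let $C$ be a compact box contained in a box $Q\sub\Omega$.
\begin{enumerate}[(a)]
\item If $C+v\sub Q$ then some $g\in G_Q$ is the translation by $v$ on $C$.
\item In the case {\rm (PL)}, let $z\in C$ and let $\cV$ be a family of boxes with union $Q$. Then some $f\in\langle G_V:V\in\cV\rangle$ coincides on $C$ with a homothety of centre $z$ and ratio in $(0,1)$. In particular, $G_Q$ can move any compact subset of $Q$ into any nonempty open subset of $Q$.
\end{enumerate}
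\end{lemma}

\begin{proof}
In the case (Rec), take a rectangle containing $C\cup(C+v)$ with closure in $Q$. Identify it with a torus and translate by $v$.

In the case (PL), note that $\id+\xi\in G_Q$ whenever $\xi:\R^n\to\R^n$ is PL, has compact support in $Q$ and has Lipschitz constant less than $1$. For (a), take a PL map $\xi$ supported in $Q$ and equal to $v$ on the convex hull of $C\cup(C+v)$, and put $g=(\id+\xi/m)^m$ with $m$ large.

For (b), take $\xi$ with $\xi(y)=z-y$ on $C$. Using the hat functions of a fine triangulation, write $\xi=\xi_1+\ldots+\xi_m$, where each $\xi_j$ is PL and supported in a member of $\cV$. For small $t>0$ all the maps $f_j=\id+t(\xi_1+\ldots+\xi_j)$, $0\le j\le m$, belong to $G_Q$. The map $f_{j-1}^{-1}f_j$ is the identity off the support of $\xi_j$, so $f=f_m$ is as required. The last assertion follows by enlarging $C$ and taking powers of $f$.
\end{proof}

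Let $C$ and $C+w$ be disjoint compact boxes in $\Omega$ and let $u\in G$ be supported in $C$. We define the {\em double} of $u$ as $\widehat u=ugu^{-1}g^{-1}$, where $g\in G$ is the translation by $w$ on $C$. It does not depend on the choice of $g$. Hence, by Lemma \ref{s:1}(a),
\begin{equation}\label{s:e}
\widehat u=u\mbox{ on }C,\quad\mbox{and}\quad \widehat u\in D_Q\mbox{ whenever }C\cup(C+w)\sub Q.
\end{equation}
A {\em flow} is a homomorphism defined on $\R$. If $(a_t)$ is a flow supported in $C$ then $(\widehat a_t)$ is a flow too.

\begin{lemma}\label{s:2}
Every group $D_Q$ is admissible.
\end{lemma}

\begin{proof}
(A1) In the case (Rec), $D_Q$ is a directed union of simple groups. In the case (PL) we use Higman's theorem \cite{Hi}: a nontrivial permutation group $K$ has simple derived subgroup provided that for all $f,g,h\in K$ with $h\ne1$ there is $k\in K$ with $hkS\cap kS=\emptyset$, where $S$ is the set of points moved by $f$ or $g$. For $K=G_Q$ this condition follows from Lemma \ref{s:1}(b).

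We next note that every box supports a flow $(a_t)$ in $G$ for which there are $\eps>0$, a vector $u\ne0$, a box $B$ and a set $S$ such that, whenever $0<|t|<\eps$,
\begin{center}
$a_t$ is the translation by $tu$ on $B$, and the set of points moved by $a_t$ is $S$.
\end{center}
In the case (Rec), rotate a rectangle along its first coordinate. In the case (PL), embed $(\R/\Z)\times[-2,2]^{n-1}$ piecewise linearly in the box, as a polygonal annulus times a cube. Put $a_t(\theta,y)=(\theta+t\psi(y),y)$, where $\psi:[-2,2]^{n-1}\to[0,1]$ is PL, vanishes near the boundary and equals $1$ on $[-1,1]^{n-1}$. For $B$ take a small box in a region where $\psi=1$ and the embedding is affine.

(A3) Take disjoint compact boxes $C,C+w\sub Q$ and such a flow supported very near the centre of $C$. Let $p$ maximize $\langle\cdot,u\rangle$ on $\overline S$. Let $(b_t)$ be the conjugate of $(a_t)$ by the translation sending the centre of $B$ to $p$; it is also supported in $C$. For $0<s<\eps$ the map $b_s$ sends the points of $S$ close to $p$ out of $S$. Hence $b_sS\ne S$ for $0<|s|<\eps$, and such $b_s$ does not commute with $a_t$ for $0<|t|<\eps$. We can take
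\[F=\{\widehat a_t:0<t<\eps\},\qquad F'=\{\widehat b_t:0<t<\eps\}.\]

(A2) Choose a box $B'\sub B$ that is disjoint from $B'+tu$ for all $t\in(\eps/2,\eps)$. By (A3) there are noncommuting $f,h\in D_{B'}$. Let $D_Q$ act on a countable set and let $\omega$ be a point of this set. The numbers $t$ for which $\widehat a_t$ fixes $\omega$, $f\omega$, $h\omega$ and $fh\omega$ form a subgroup of countable index in $\R$. It is uncountable, hence dense, so it contains some $t\in(\eps/2,\eps)$.

The element $f'=\widehat a_tf\widehat a_t^{-1}$ agrees with $f$ at $\omega$ and at $h\omega$. It is supported in $B'+tu$, so it commutes with $h$. Therefore
\[fh\omega=f'h\omega=hf'\omega=hf\omega.\]
As $\omega$ was arbitrary, the action has a nontrivial kernel. By (A1) the action is trivial.
\end{proof}

A {\em chart} of a PL manifold is an open set $U$ that is PL homeomorphic to a box. The notation $G_U$, $D_U$ makes sense for charts as well.

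\begin{lemma}\label{s:3}
Let $\cV$ be a family of charts with connected union, let $W\sub\bigcup\cV$ be open and nonempty, and put $H=\langle D_V:V\in\cV\rangle$. For all $V\in\cV$ and $g\in G_V$ there is a PL homeomorphism $\tilde g$, compactly supported in $W$, such that $g\tilde g^{-1}\in H$.
\end{lemma}

\begin{proof}
Choose $V=V_0,\ldots,V_m\in\cV$ and $V_{m+1}=W$ so that consecutive sets meet. Put $g_0=g$ and $g_{j+1}=k_jg_jk_j^{-1}$, where $k_j\in G_{V_j}$ moves the support of $g_j$ into $V_j\cap V_{j+1}$. Then $g_jg_{j+1}^{-1}\in D_{V_j}$, so we can take $\tilde g=g_{m+1}$.
\end{proof}

\begin{lemma}\label{s:4}
If a box $Q\sub\Omega$ is the union of a family $\cV$ of boxes then $D_Q$ equals $H=\langle D_V:V\in\cV\rangle$.
\end{lemma}

\begin{proof}
In the case (Rec) it suffices to consider the transposition of rectangles $R$ and $R+v$ with closures in $Q$. Take a large $m$ and cut $R$ into rectangles $R'$ of diameter less than $|v|/m$. The rectangles $R'+jv/m$, $0\le j\le m$, are pairwise disjoint. By the Lebesgue number lemma, the closures of any two consecutive ones lie in a member of $\cV$. The transpositions of consecutive rectangles are thus in $H$, and so is the transposition of $R'$ and $R'+v$.

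In the case (PL), let $g\in G_V$ with $V\in\cV$ and let $K\sub Q$ be compact. Lemma \ref{s:3} with $W=Q\setminus K$ gives an element of $H$ that agrees with $g$ on $K$. By induction the same holds for all $g\in\langle G_V:V\in\cV\rangle$. Now every $u\in D_Q$ is a product of commutators of elements supported in a compact box $C\sub Q$. By Lemma \ref{s:1}(b) and the above, some $k\in H$ maps $C$ into a member $V$ of $\cV$. Then $kuk^{-1}\in D_V$, whence $u\in H$.
\end{proof}

Suppose now that we are given a homomorphism $D_\Omega\to\SA(X)$, where $\dim X=d\ge1$. We write the resulting action as $x\mapsto gx$.

\begin{definition}\label{s:5}
The {\em support} $\sigma(x)$ of a point $x\in X$ is the set of $z\in\Omega$ such that $D_Q$ moves $x$ for every box $Q$ with $z\in Q\sub\Omega$.
\end{definition}

\begin{theorem}\label{s:6}
For every $x\in X$ the following hold.
\begin{enumerate}[(a)]
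\item $|\sigma(x)|\le d^2+3d$.
\item If a box $Q\sub\Omega$ misses $\sigma(x)$ then $D_Q$ fixes $x$.
\item If $g\in D_\Omega$ is continuous at $z\in\sigma(x)$ then $gz\in\sigma(gx)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Surround finitely many points of $\sigma(x)$ by disjoint boxes. The corresponding groups $D_Q$ commute and move $x$. Being simple, they are isomorphic to their images in $\SA(X)$, so Theorem \ref{m:6} applies.

(b) The box $Q$ is a union of boxes $V$ such that $D_V$ fixes $x$. Apply Lemma \ref{s:4}.

(c) Given a box $W\ni gz$, choose a box $V\ni z$ with $\overline{gV}\sub W$. Then $D_W$ contains $gD_Vg^{-1}$, which moves $gx$.
\end{proof}

\section{Supports and dimension}\label{d}

We keep the notation of Section \ref{s}. Here is our main estimate.

\begin{theorem}\label{d:1}
Let $D_\Omega\to\SA(X)$ be a nontrivial homomorphism, where $\dim X=d$, and let $r=\max_{x\in X}|\sigma(x)|$. Then
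\[n\le rn\le d.\]
If $rn=d$ then every $r$-element set is the support of only finitely many points.
\end{theorem}

The diagonal action on $\Omega^r$ shows that the bound is sharp. Note that $X$ is infinite by (A2), so $d\ge1$. Moreover, $1\le r<\infty$ by Theorem \ref{s:6}(a) and (b).

Fix an $r$-element set $\Sigma=\{z^1,\ldots,z^r\}$ for which $Y=\{y\in X:\sigma(y)=\Sigma\}$ is nonempty. We first construct elements whose fixed sets serve as coordinates.

\begin{lemma}\label{d:2}
There are an open interval $I$ and elements $\tau_v,h_{\alpha,t}\in D_\Omega$, where $v\in I^{rn}$, $1\le\alpha\le rn$ and $t\in I$, with the following property. Given $\alpha$ and $t$, for all $v$ outside a finite union of hyperplanes and all $y\in Y$,
\[h_{\alpha,t}\mbox{ fixes }\tau_vy\quad\mbox{if and only if}\quad v_\alpha>t.\]
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that the boxes $Q_l=z^l+(-5\delta,5\delta)^n$ are disjoint and contained in $\Omega$, and put $I=(-\delta,\delta)$. Write $v=(v^1,\ldots,v^r)$ with $v^l\in I^n$, and regard $\alpha$ as a pair $(l,i)$, so that $v_\alpha=v^l_i$. Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$.

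By Lemma \ref{s:1}(a), some element supported in $z^l+I^n$ is the translation by $v^l$ near $z^l$. Its double, taken with $C=z^l+\overline I^{\,n}$ and $w=-3\delta e_1$, lies in $D_{Q_l}$. Let $\tau_v$ be the product of these $r$ doubles. Theorem \ref{s:6}(c) and the maximality of $r$ give
\[\sigma(\tau_vy)=\{z^1+v^1,\ldots,z^r+v^r\}\quad\mbox{for all }y\in Y.\]

For $\alpha=(l,i)$ and $t\in I$ consider the box $R=z^l+\{s\in I^n:s_i<t\}$. There is $u\in G$, supported in $\overline R$, which moves every point of $R$ and is continuous at all points of $R$ off one hyperplane. Indeed, in the case (Rec) we swap two halves of the corresponding rectangle. In the case (PL) we put $u(z)=z+\frac12{\rm dist}(z,\R^n\setminus R)\,e_1$. Let $h=h_{\alpha,t}$ be the double of $u$ with $C=\overline R$ and $w=-3\delta e_i$.

If $v_\alpha>t$ then the box $\{z\in Q_l:z_i<z^l_i+v^l_i\}$ contains $C\cup(C+w)$ and misses $\sigma(\tau_vy)$. Hence $h$ fixes $\tau_vy$, by \eqref{s:e} and Theorem \ref{s:6}(b).

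If $v_\alpha<t$ and $z^l+v^l$ is off the exceptional hyperplane, then $h$ is continuous at $z^l+v^l$ and sends it to another point of $Q_l$. That point lies in $\sigma(h\tau_vy)$ but not in $\sigma(\tau_vy)$. Hence $h$ moves $\tau_vy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{d:1}]
For each $\alpha$, the interval $I$ is a countable union of sets $T$ such that the images of $h_{\alpha,t}$, $t\in T$, lie in one semialgebraic family. By the Baire theorem one of these sets, say $T_\alpha$, is dense in an open interval $J_\alpha\sub I$. Let $\cE$ be a semialgebraic family containing the sets $\Fix(h_{\alpha,t})\sub X$ for all $\alpha$ and $t\in T_\alpha$, as well as all coordinate half-spaces $\{x\in X:x_j<s\}$. Let $C$ be its constant from Lemma \ref{m:1}.

Only now take distinct points $y_1,\ldots,y_p\in Y$, where $p\ge1$. For every $v\in\prod_\alpha J_\alpha$ the points $\tau_vy_1,\ldots,\tau_vy_p$ are separated by finitely many coordinate half-spaces with rational $s$. By the Baire theorem again, a single collection of, say, $q$ half-spaces does this for all $v$ in a set $W$ that is dense in a box $\prod_\alpha J'_\alpha\sub\prod_\alpha J_\alpha$.

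Given $k$, choose $k$ numbers $t\in T_\alpha\cap J'_\alpha$ for each $\alpha$. They divide $\prod_\alpha J'_\alpha$ into $(k+1)^{rn}$ open cells. In every cell pick one $v\in W$ avoiding the finitely many hyperplanes that Lemma \ref{d:2} attaches to the chosen pairs $(\alpha,t)$. Consider the points $\tau_vy_j$. Those coming from different cells are separated by the chosen sets $\Fix(h_{\alpha,t})$, and those coming from one cell by the $q$ half-spaces. Therefore
\begin{equation}\label{d:e}
p\,(k+1)^{rn}\le C\,(rnk+q)^d\quad\mbox{for every }k\ge1.
\end{equation}
Letting $k\to\infty$ we get $rn\le d$. If $rn=d$ we get $p\le Cd^d$. Since $C$ does not depend on $p$, the set $Y$ is then finite.
\end{proof}

\begin{corollary}\label{d:3}
If $M$ is a PL manifold of dimension $n\ge2$, then $\PL_0(M)$ has no faithful action by semialgebraic bijections on a set of dimension less than $n$. The same is true of the derived subgroup of $\Rec(M)$ for a nonempty multirectangle $M\sub\R^n$. In particular, Problem \ref{i:2}(a) has a positive answer.
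\end{corollary}

\begin{proof}
Each of these groups contains a group $D_\Omega$ with $\Omega\sub\R^n$, and rectangle exchanges are semialgebraic.
\end{proof}

The {\em scissors congruence group} of a Euclidean polytope consists of its piecewise isometries with finitely many polytopal pieces, taken modulo null sets.

\begin{corollary}\label{d:4}
Let $P\sub\R^n$ and $P'\sub\R^d$ be polytopes with nonempty interior. If the scissors congruence group of $P$ embeds into that of $P'$, then $n\le d$.
\end{corollary}

\begin{proof}
The first group contains a group $D_\Omega$ of type (Rec). Let $X$ be the semialgebraic set of frames $(x,b_1,\ldots,b_d)$, where $(b_j)$ is a basis of $\R^d$ and $x+\eps b_1+\ldots+\eps^db_d\in P'$ for all small $\eps>0$. Such a curve meets each hyperplane in a finite set. Thus for small $\eps$ it lies in the interior of exactly one piece of a given scissors congruence $g$ of $P'$. Applying the isometry of that piece, we obtain a faithful semialgebraic action on $X$. The frame is fixed exactly when this isometry is the identity.

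Repeat the proof of Theorem \ref{d:1} for this action, with $p=1$ and $q=0$. Choose $T_\alpha$ so that the pieces of the images of $h_{\alpha,t}$, $t\in T_\alpha$, are cut out by a bounded number of hyperplanes. The number of atoms is then at most the number of regions determined by $O(k)$ hyperplanes in $\R^d$. This is $O(k^d)$, so \eqref{d:e} holds with the present $d$.
\end{proof}

\section{Rigidity in equal dimensions}\label{r}

In this final section we complete the solution of Problems \ref{i:1} and \ref{i:2}. The first result is the PL counterpart of \cite[Theorem 1.3]{Hu}.

\begin{theorem}\label{r:1}
Let $M$ be a connected PL manifold without boundary of dimension $n\ge2$, and let $N$ be a compact PL manifold. If a homomorphism $\rho:\PL_0(M)\to\PL(N)$ has nonabelian image, then $n\le\dim N$.

If $n=\dim N$, then there are an invariant open set $N_0\sub N$ and a finite PL covering $\pi:N_0\to M$ such that $\pi\circ\rho(g)=g\circ\pi$ for all $g$. The action on $N\setminus N_0$ factors through an abelian group.
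\end{theorem}

\begin{proof}
Realize $N$ as a compact polyhedron in a Euclidean space, so that $\PL(N)\sub\SA(N)$. Observe that
\begin{center}
$(*)$ an action of $\PL_0(M)$ that is trivial on all the groups $D_U$ has abelian image.
\end{center}
Indeed, by Lemma \ref{s:3} every generator then acts as an element of $G_W$ for one fixed chart $W$, and $G_W/D_W$ is abelian. Hence $\rho$ is nontrivial on some $D_U$, and $n\le\dim N$ by Theorem \ref{d:1}. From now on let $n=\dim N$.

\smallskip
{\em The map $\pi$.} For $x\in N$ let $\sigma(x)$ be the set of $z\in M$ such that $D_U$ moves $x$ for every chart $U\ni z$. Its trace on a chart is the support from Definition \ref{s:5}, and $\sigma(gx)=g\sigma(x)$ for all $g\in\PL_0(M)$. By Lemma \ref{s:1}(a) and connectedness, $\PL_0(M)$ is transitive on $M$, and the stabilizer of $z$ is transitive on $M\setminus\{z\}$. Thus any two points lie in a common chart, and Theorem \ref{d:1} gives $|\sigma(x)|\le1$.

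Put $N_0=\{x:\sigma(x)\ne\emptyset\}$ and define $\pi$ by $\sigma(x)=\{\pi(x)\}$. By Theorem \ref{s:6}(b), $\pi^{-1}(U)$ is the set of points moved by $D_U$, for every chart $U$. Hence $N_0$ is open and nonempty and $\pi$ is continuous. The assertion on $N\setminus N_0$ follows from $(*)$. The fibres of $\pi$ are finite by Theorem \ref{d:1}, and by transitivity they all have the same size $p\ge1$.

\smallskip
{\em It is a covering.} Fix a countable family of compact subsets of $N_0$ whose interiors form a base. The compact sets $Z=\pi(K_1)\cap\ldots\cap\pi(K_p)$, where $K_1,\ldots,K_p$ are disjoint members of this family, cover $M$. By the Baire theorem one such $Z$ contains a chart $B$. Each fibre over $Z$ has exactly one point in each $K_j$, so $\pi$ maps $K_j\cap\pi^{-1}(Z)$ homeomorphically onto $Z$. Thus $B$ is evenly covered. By transitivity, $\pi$ is a covering.

\smallskip
{\em It is piecewise linear.} Let $B$ be any evenly covered chart and let $s:B\to N_0$ be one of its $p$ continuous sections. We claim that $s$ is a PL embedding on some nonempty open set. This will finish the proof: applying the claim to the sections one after another, we see that $\pi$ is a PL covering over some nonempty open set, and hence everywhere.

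After shrinking $B$, we may regard $B$ as a box and $s(B)$ as an open subset of $\R^n$, by means of PL charts. Every $g\in G_B$ permutes the $p$ components of $\pi^{-1}(B)$. Hence $sg^{p!}s^{-1}$ is a restriction of $\rho(g^{p!})$ and is PL. Fix a box $B_1$ with closure in $B$. Lemma \ref{s:1}(a), applied to $v/p!$, now shows that
\[\varphi_v(y)=s\big(s^{-1}(y)+v\big)\]
is PL on $s(B_1)$ for all small $v$.

Each $\varphi_v$ is affine on some rational ball $O\sub s(B_1)$, and for fixed $O$ the set of such $v$ is closed. By the Baire theorem there are $O$ and $v_0$ such that
\[s(z+v)=A_v(s(z))\quad\mbox{for }z\in s^{-1}(O)\mbox{ and }v\mbox{ near }v_0,\]
where the $A_v$ are invertible affine maps depending continuously on $v$. Integrate this identity against a smooth probability density $\beta(v)$ concentrated near $v_0$. The left side becomes smooth in $z$. The affine map $\int A_v\beta(v)\,dv$ is close to $A_{v_0}$, hence invertible. It follows that $s$ is smooth on $s^{-1}(O)$.

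By Sard's theorem, $Ds$ is invertible at some point; we may assume that this point is $0$ and $s(0)=0$. By Lemma \ref{s:1}(b) there is $\lambda\in(0,1)$ such that $y\mapsto s(\lambda s^{-1}(y))$ is PL near $0$. This map fixes $0$ and has derivative $\lambda\cdot\id$ there. A PL map fixing $0$ is positively homogeneous near $0$, so it equals $\lambda\cdot\id$ near $0$. Thus $s(\lambda z)=\lambda s(z)$ for small $z$, and
\[s(z)=\lim_{k\to\infty}\lambda^{-k}s(\lambda^kz)=Ds(0)z.\]
The claim follows.
\end{proof}

\begin{corollary}\label{r:2}
Let $M$ and $N$ be closed connected PL manifolds with $\dim M\ge\max(\dim N,2)$. If $\PL_0(M)$ embeds into $\PL(N)$ then $N$ is a finite PL covering of $M$. For simply connected $M$, such an embedding exists if and only if $M$ and $N$ are PL homeomorphic.
\end{corollary}

\begin{proof}
The set $N_0$ is open, compact and nonempty, so $N_0=N$.
\end{proof}

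We finally turn to Problem \ref{i:2}(b). A linear map is {\em monomial} if its matrix is the product of an invertible diagonal matrix and a permutation matrix. After correction on null sets, such a map takes multirectangles to multirectangles and conjugates the corresponding groups.

We shall use Rubin's theorem \cite{Ru} in the following form. Let $Z_1,Z_2$ be compact Hausdorff spaces without isolated points and let $\Gamma_i$ be a group of homeomorphisms of $Z_i$. Suppose that, whenever $U\sub Z_i$ is open and $z\in U$, the orbit of $z$ under the elements of $\Gamma_i$ supported in $U$ is somewhere dense. Then every isomorphism $\Gamma_1\to\Gamma_2$ is induced by a homeomorphism $Z_1\to Z_2$.

\begin{theorem}\label{r:3}
Let $M_i\sub\R^{n_i}$ be nonempty multirectangles and let $\rho:\Rec(M_1)\to\Rec(M_2)$ be an isomorphism. Then $n_1=n_2$, and there are a monomial map $L$ and a rectangle exchange $\varphi:M_1\to L^{-1}M_2$ such that $\rho$ is the conjugation by $L\circ\varphi$.
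\end{theorem}

\begin{proof}
By Corollary \ref{d:3}, $n_1=n_2=n$. Let $\fA_i$ be the Boolean algebra of multirectangles contained in $M_i$. As observed in \cite{CL}, Rubin's theorem applies to the Stone spaces of these algebras. Indeed, every ultrafilter contains arbitrarily small rectangles, and these can be transposed into any nonempty multirectangle. We obtain an isomorphism $\Phi:\fA_1\to\fA_2$ with $\Phi(gE)=\rho(g)\Phi(E)$.

The function $E\mapsto\vol\Phi(E)$ is nonnegative, additive and invariant under transpositions. Cutting into small pieces, we see that it takes equal values on rectangles that are translates of each other. It is therefore a constant multiple of the volume.

\smallskip
{\em The linear map.} Identify a rectangle $B\sub M_1$ with a torus. Let $a_v\in\Rec(M_1)$, $v\in\R^n$, be its translations and put $b_v=\rho(a_v)$. By the preceding paragraph, $v\mapsto b_vE$ is continuous in measure for every $E\in\fA_2$.

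For a rational rectangle $O\sub\Phi(B)$, let $V_O$ be the set of $v$ such that $b_v$ is a translation on $O$, say by $w(v)$. If $v_k\in V_O$ and $v_k\to v$, then the sets $O+w(v_k)$ converge in measure, so $w(v_k)$ converges to some $w$. Then $b_vE=E+w$ for every rectangle $E\sub O$. Hence $V_O$ is closed and $w(\cdot)$ is continuous on it.

The sets $V_O$ cover $\R^n$, so one of them has an interior point $v_0$. Replace $O$ by $b_{v_0}O$. Then for some $\delta>0$ and all $|v|<\delta$, the map $b_v$ is the translation by a vector $L(v)$ on $O$, where $L$ is continuous and $L(0)=0$. Evaluating $b_ub_v=b_{u+v}$ at an interior point of $O$ shows that $L$ is additive near $0$. After decreasing $\delta$, it is the restriction of a linear map. This map is invertible. Otherwise, for some small $v\ne0$, the map $a_v$ would preserve every rectangle contained in $\Phi^{-1}(O)\sub B$, which is impossible.

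\smallskip
{\em The local form of $\Phi$.} Choose a rectangle $C\sub\Phi^{-1}(O)$ of diameter less than $\delta$ and a point $z\in C$. Write $\cU_z=\{E\in\fA_1:z\in E\}$. The ultrafilter $\Phi(\cU_z)$ contains $O$ and converges to some $y\in\R^n$. If $z+v\in C$, then $\Phi(\cU_{z+v})=b_v\Phi(\cU_z)$ converges to $y+Lv$. Thus the affine map $A(z+v)=y+Lv$ satisfies
\[A(E)\sub\overline{\Phi(E)}\quad\mbox{for every multirectangle }E\sub C.\]
In particular, $A(C)\cap\Phi(C)$ has nonempty interior, so there is a rectangle $C_0\sub C$ with $\Phi(C_0)\sub A(C)$. For $E\sub C_0$ the set $\Phi(E)$ lies in $A(C)$ and meets $A(C\setminus E)\sub\overline{\Phi(C\setminus E)}$ in a null set. Hence $\Phi(E)=A(E)$ up to a null set.

The parallelepiped $A(C_0)$ is therefore a multirectangle up to a null set. Its facets must be parallel to coordinate hyperplanes, so $L$ is monomial. Composing $\rho$ with the conjugation by $L^{-1}$, we may assume that $\Phi(E)=E+w$ for a fixed $w$ and all multirectangles $E\sub C_0$.

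\smallskip
{\em The global form.} Partition $M_1$ into finitely many rectangles $R_j$, so small that some $g_j\in\Rec(M_1)$ translates $R_j$ into $C_0$. Put
\[\varphi(x)=\rho(g_j)^{-1}(g_jx+w)\quad\mbox{for }x\in R_j.\]
Then $\varphi(E)=\Phi(E)$ for all $E\in\fA_1$. Hence $\varphi$ is a rectangle exchange of $M_1$ onto $M_2$, and $\rho(g)=\varphi g\varphi^{-1}$ for every $g$.
\end{proof}

\begin{corollary}\label{r:4}
The groups $\Rec(M_1)$ and $\Rec(M_2)$ are isomorphic if and only if $n_1=n_2$ and some rectangle exchange maps $M_1$ onto a monomial image of $M_2$.
\end{corollary}

\end{document}
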